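\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Pic}{\mathcal{P}ic}
\newcommand{\Lm}{\mathrm{L}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
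\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title{\bf Spaces of algebraic and motivic maps from curves to projective spaces and Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Segal's theorem and its real analogues say that spaces of algebraic maps of large degree approximate spaces of continuous maps. We prove such a theorem over every perfect field, with continuous maps replaced by the mapping space of motivic homotopy theory. The source is any smooth projective curve and the target is a projective space or a Grassmannian. The approximation holds in stable motivic homotopy theory, in a range of dimensions and weights which grows linearly with the degree. For $\PP^n$ with $n\geq3$, over an infinite perfect field, we also obtain isomorphisms of unstable homotopy sheaves. In particular the varieties of rational functions are finite dimensional models for the $\PP^1$-loop space of the motivic sphere $\A^{n+1}\setminus0$. The case of degree one gives the $\PP^1$-Freudenthal suspension theorem for these spheres in every characteristic.
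\end{abstract}

\section{Introduction.}

The algebraic maps of a fixed degree between two varieties form a finite dimensional space. In favourable cases this space captures more and more of the homotopy type of the space of all maps as the degree grows. The model for all results of this kind is the following.

\begin{thm}[G. Segal, \cite{Se}]\label{thm:segal}
Let $M_g$ be a compact Riemann surface of genus $g$. The inclusion of the holomorphic maps $M_g\to\mathbb{CP}^n$ of degree $d$ into the continuous ones is a homology equivalence through dimension $(2n-1)(d-2g)-1$. For $g=0$ it is a homotopy equivalence in that range.
\end{thm}

Kirwan \cite{Ki} extended this to Grassmannians, and Mostovoy \cite{Mo} to maps $\mathbb{CP}^m\to\mathbb{CP}^n$. Adamaszek, Kozlowski and Yamaguchi \cite{AKY} proved an analogue for maps $\mathbb{RP}^m\to\mathbb{RP}^n$. Their starting point was the following real version of Theorem \ref{thm:segal}.

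\begin{thm}[A. Kozlowski and K. Yamaguchi; see {\cite[Theorem 3.3]{AKY}}]\label{thm:real}
Let $n\geq2$ and $d\geq1$. Consider the tuples $(f_0,\dots,f_n)$ of real polynomials in one variable, with $f_0$ monic of degree $d$ and the others of lower degree, which have no common real root. The natural map from this space to $\Omega S^n$ is a homotopy equivalence through dimension $(n-1)(d+1)-2$.
\end{thm}

The existence of both a real and a complex theorem suggests that the phenomenon does not depend on the ground field. Over a field $k$, the tuples as above which generate the unit ideal form a smooth variety $\Rat_d^n$, the variety of based maps $\PP^1\to\PP^n$ of degree $d$. The homotopy theory of Morel and Voevodsky \cite{MV} supplies a substitute for the space of continuous maps, the $\PP^1$-loop space $\Omega^{2,1}\PP^n$. Its part of any given degree is equivalent to $\Omega^{2,1}(\A^{n+1}\setminus0)$. One can therefore ask whether Segal's theorem holds over $k$.

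Some pieces of the answer are known. Cazanave \cite{Ca} showed that the homotopy classes of based maps $\PP^1\to\PP^1$ form the group completion of the monoid of naive homotopy classes of rational functions. Farb and Wolfson \cite{FW} and Horel \cite{Hor} studied the stability of the \'etale or motivic cohomology of varieties of this type; see also \cite[Question 30]{GW}. Since $\Rat_1^n=\A^1\times(\A^n\setminus0)$, the case $d=1$ is a Freudenthal theorem for suspension by $\PP^1$. Asok, Bachmann and Hopkins \cite{ABH} proved such a theorem in characteristic zero, for a large class of spaces. We know of no comparison with the mapping space in a range that grows with $d$. The simplest case of our results provides one, in exactly the range of Theorem \ref{thm:real}.

\begin{thm}\label{thm:intro}
Let $k$ be an infinite perfect field and $n\geq3$. The natural map
$$\Rat_d^n\longrightarrow\Omega^{2,1}(\A^{n+1}\setminus0)$$
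induces isomorphisms of $\A^1$-homotopy sheaves through dimension $(n-1)(d+1)-2$.
\end{thm}

\paragraph{Outline of the paper.}
The results are stated in Section \ref{sec:results}. There are three parts.
\begin{itemize}
\item \textbf{Spaces of bundles.} In Section \ref{sec:bundles} we express the motivic mapping space as the homotopy fibre of a map between stacks of bundles. The strict fibre of the same map is the variety of algebraic maps.
\item \textbf{Finite-dimensional approximation.} In Section \ref{sec:approx} we stratify a discriminant in the larger stack. This filters the strict fibre and the homotopy fibre at once, and the two filtrations can be compared by induction on the degree. The result holds for all curves, all $n\geq1$ and all perfect fields, and also for Grassmannians.
\item \textbf{Homotopy sheaves.} In Section \ref{sec:unstable} we pass from stable to unstable homotopy theory, and deduce Theorem \ref{thm:intro} and the suspension theorem.
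\end{itemize}

Several of the ideas used are not new. The view of the stack of bundles as a mapping space is that of Atiyah and Bott \cite{AB}, and Kirwan \cite{Ki} related it to Segal's theorem. Its motivic form for the curve $\PP^1$ is close to a theorem of Bachmann \cite{B1}. The induction on the number of common zeros goes back to \cite{Se}, and the stacks of subsheaves we use are those of Laumon \cite{La}. The new step is to transport their stratification to the motivic mapping space, which has no discriminant of its own.

\section{Notation and statement of results.}\label{sec:results}

\subsection{Notation.}

Throughout, $k$ is a perfect field and $C$ is a smooth, projective, geometrically connected curve of genus $g$ over $k$. Let $\Sm$ be the category of smooth separated $k$-schemes of finite type. A \emph{presheaf} is a presheaf of spaces on $\Sm$, and limits and colimits are homotopy limits and colimits. Schemes and stacks are regarded as presheaves. A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf, and $\Lm$ is the localization onto motivic spaces. We write $\pi_iX$ for the Nisnevich homotopy sheaves of $\Lm X$.

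\paragraph{Spaces of maps.}
For a presheaf $Y$ and $U\in\Sm$ put
$$\Mor(C,Y)(U)=Y(C\times U),\qquad \Map(C,Y)(U)=(\Lm Y)(C\times U).$$
The second is the motivic mapping space. The stack $B\Gm$ is a motivic space, so $\Map(C,B\Gm)$ is the Picard stack $\Pic$ of $C$.

Fix $r,n\geq1$, put $N=r+n$, and let $\Gr$ be the Grassmannian of $r$-planes in $k^N$. For $r=1$ it is $\PP^n$. A morphism $C\to\Gr$ is a subbundle $K\subset\cO^N$, and its degree is $-\deg K$. The dual of the determinant of the tautological bundle gives a map $\Map(C,\Gr)\to\Pic$. So this space also splits according to degree, and we have natural maps
$$i_d:\Mor_d(C,\Gr)\longrightarrow\Map_d(C,\Gr).$$
We write $\mu_{\max}$ and $\mu_{\min}$ for the largest and smallest Harder--Narasimhan slopes of a vector bundle on $C$.

\paragraph{Dimension and weight.}
Let $\SH^{S^1}(k)$ and $\SH(k)$ be the categories of motivic $S^1$-spectra and $\PP^1$-spectra. For $a\in\mathbb Z$ and $w\geq0$, let
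$$\cS^1(a,w)\subset\SH^{S^1}(k),\qquad\cS(a,w)\subset\SH(k)$$
be the smallest classes which are closed under colimits and extensions and contain $\Sigma^a\,\Gm^{\wedge w}\wedge U_+$ for all $U\in\Sm$. These classes shrink as $a$ or $w$ increases. In the usual notation $\cS(a,w)=\Sigma^{a+w,w}\SH(k)^{\rm veff}$.

For a map $f$ of presheaves, let $Q(f)$ be the cofibre of $\Sigma^\infty_{S^1}f_+$, and let $Q^{\st}(f)$ be its image in $\SH(k)$. We call $f$ an \emph{$(a,w)$-equivalence} if $Q^{\st}(f)\in\cS(a,w)$.

\subsection{Finite-dimensional approximations.}

\begin{thm}[\textbf{Projective spaces}]\label{thm:P}
Let $n\geq1$ and $d\geq2g$, and put $e=d-2g+1$. Then
$$i_d:\Mor_d(C,\PP^n)\longrightarrow\Map_d(C,\PP^n)$$
is an $((n-1)e,\,ne)$-equivalence.
\end{thm}

\begin{thm}[\textbf{Grassmannians}]\label{thm:G}
Let $r\geq2$, $e\geq1$ and $d\geq Ne+r(2g+1)$. Let $\Mor_d^e\subset\Mor_d(C,\Gr)$ be the open subscheme where $\mu_{\max}(K)\leq-2g-e$. Then the restriction of $i_d$ to $\Mor_d^e$ is an $((n-1)e,\,ne)$-equivalence. If $g=0$, so is $i_d$ itself.
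\end{thm}

These are proved in Section \ref{sec:approx}. Motivic cohomology of smooth schemes vanishes in negative weights, so both maps induce isomorphisms on motivic cohomology in all weights less than $ne$.

\medskip\noindent{\bf Remark.}
The complex realization of an object of $\cS((n-1)e,ne)$ is $(2n-1)e$-connective, and its real realization is $(n-1)e$-connective. Thus the slopes $2n-1$ and $n-1$ of Theorems \ref{thm:segal} and \ref{thm:real} both come from the single bidegree in Theorem \ref{thm:P}.

\subsection{Homotopy sheaves.}

For a line bundle $M$ on $C$, let $A(M)\subset H^0(C,M)^{n+1}$ be the variety of tuples of sections without a common zero. Let $F(M)$ be the fibre of $\Map(C,\PP^n)\to\Pic$ over $M$. We call a map \emph{$q$-connected} if it is an isomorphism on $\pi_i$ for $i<q$ and an epimorphism on $\pi_q$.

\begin{thm}[\textbf{Unstable approximation}]\label{thm:U}
Let $k$ be infinite, $n\geq3$ and $d\geq2g$, and put $q=(n-1)(d-2g+1)-1$.
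\begin{enumerate}
\item[\rm(i)] For every line bundle $M$ of degree $d$, the map $A(M)\to F(M)$ is $q$-connected.
\item[\rm(ii)] For $C=\PP^1$, the maps $i_d:\Mor_d(\PP^1,\PP^n)\to\Map_d(\PP^1,\PP^n)$ and $\Rat^n_d\to\Omega^{2,1}(\A^{n+1}\setminus0)$ are $q$-connected.
\end{enumerate}
\end{thm}

\begin{cor}[\textbf{Suspension theorem}]\label{cor:F}
Over an infinite perfect field of any characteristic, and for $n\geq3$, the suspension map
$$E:\A^n\setminus0\longrightarrow\Omega^{2,1}\Sigma^{2,1}(\A^n\setminus0)\simeq\Omega^{2,1}(\A^{n+1}\setminus0)$$
is $(2n-3)$-connected.
\end{cor}

In characteristic zero this is a case of the main theorem of \cite{ABH}, which we do not use. Theorem \ref{thm:U} and Corollary \ref{cor:F} are proved in Section \ref{sec:unstable}.

\medskip\noindent{\bf Remark.}
For $n=1,2$ we prove only the stable Theorem \ref{thm:P}. We also do not treat the sources of higher dimension considered in \cite{Mo,AKY}, since Lemma \ref{lem:pull} uses the fact that $C$ is a union of two affine open sets.

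\section{Spaces of bundles.}\label{sec:bundles}

\subsection{The mapping space as a fibre.}

Let $P\subset\SL_N$ be the stabilizer of an $r$-plane, and $H_m\subset\GL_m$ the stabilizer of a non-zero vector. In this subsection $G$ is one of $\GL_m$, $\SL_N$, $P$, $H_m$. All $G$-torsors are Zariski locally trivial. If $U\in\Sm$ is affine, every $G$-torsor on $U\times\A^j$ is isomorphic to one pulled back from $U$. This follows from Lindel's theorem for vector bundles \cite{Li}, because extensions split over an affine base and units on $U\times\A^j$ come from $U$. We write $\Bun_G=\Mor(C,BG)$.

\begin{lemma}\label{lem:pull}
{\rm(i)} If $Z$ is a motivic space or $Z=BG$, then $\Lm(X\times_ZY)\simeq\Lm X\times_{\Lm Z}\Lm Y$ for all presheaves $X,Y$ over $Z$.

{\rm(ii)} The natural map $\Lm\Bun_G\to\Map(C,BG)$ is an equivalence.
\end{lemma}

\begin{proof}
The functor $\Lm$ preserves finite products and commutes with base change along maps of motivic spaces \cite[Proposition 3.15]{Hoy}. Since $X\times_ZY=(X\times Y)\times_{Z\times Z}Z$, this gives (i) when $Z$ is a motivic space.

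Let $\Sing X(U)=|X(U\times\Delta^\bullet)|$, with $\Delta^\bullet$ the algebraic simplices. The map $X\to\Sing X$ is a motivic equivalence, and so is any map which is an equivalence on affine schemes. We use two facts from \cite{AHW1,AHW2}.
\begin{enumerate}
\item[(a)] For $G$ as above, $\Sing BG\to\Lm BG$ is an equivalence on affine $U\in\Sm$.
\item[(b)] Geometric realization preserves a pullback of simplicial spaces whose base has constant $\pi_0$ (as a simplicial set).
\end{enumerate}
For affine $U$, (b) applies to the base $BG(U\times\Delta^\bullet)$. Hence $\Sing(X\times_{BG}Y)$ agrees on affines with $\Sing X\times_{\Lm BG}\Sing Y$, and (i) for $BG$ follows from the first case.

For (ii), cover $C$ by affine open sets $C_0,C_1$, with intersection $C_{01}$. For affine $U$, gluing of torsors and (b) give
$$\Sing\Bun_G(U)\simeq\Sing BG(C_0\times U)\times_{\Sing BG(C_{01}\times U)}\Sing BG(C_1\times U).$$
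By (a) and Zariski descent, the right side is $(\Lm BG)(C\times U)$.
\end{proof}

\noindent{\bf Definition.}
Put $\cB=\Bun_{\SL_N}$ and $B=\Lm\cB$, both pointed by the trivial bundle. For a presheaf $Y$ over $\cB$ we define its strict fibre, its homotopy fibre and their difference:
$$Y_0=Y\times_{\cB}\pt,\qquad Y^\flat=Y\times_B\pt,\qquad R(Y)=Q(Y_0\to Y^\flat).$$
The functor $Y\mapsto Y^\flat$ preserves colimits. By Lemma \ref{lem:pull}(i) it preserves motivic equivalences, and $\Lm(\cB^\flat)\simeq\pt$.

\begin{lemma}\label{lem:fibre}
{\rm(i)} The map $(\Bun_P)_0\to\Lm(\Bun_P^\flat)$ is the natural map $\Mor(C,\Gr)\to\Map(C,\Gr)$.

{\rm(ii)} The Nisnevich sheaf $B$ is connected.
\end{lemma}

\begin{proof}
We have $\Gr=BP\times_{B\SL_N}\pt$. By Lemma \ref{lem:pull}(i), this pullback is preserved by $\Map(C,-)$ as well as by $\Mor(C,-)$. Now (i) follows from Lemma \ref{lem:pull}(ii) for $P$ and $\SL_N$.

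For (ii) we use Morel's criterion: a pointed motivic space is $j$-connected if its spaces of sections over all finitely generated fields $k'/k$ are $j$-connected (\cite[Lemma 6.1.3]{M1}, together with \cite{HK} when $k$ is finite). The sheaf $\Lm B\SL_N$ is simply connected, since $\SL_N$ of a local ring is generated by elementary matrices. The Nisnevich site of $C_{k'}$ has homotopy dimension at most one. Hence $B(k')=(\Lm B\SL_N)(C_{k'})$ is connected.
\end{proof}

\subsection{Purity for homotopy fibres.}

For a vector bundle $\cN$ on a presheaf $Y$, let $\Th(Y,\cN)$ be the cofibre of $\cN\setminus0\to\cN$. If $\cN$ has rank $c$, its suspension spectrum lies in $\cS^1(c,c)$: locally, $Y$ is a colimit of smooth schemes on which $\cN$ is trivial. For $f:X\to Y$, let $Q(f,\cN)$ be the cofibre of $\Sigma^\infty_{S^1}\Th(X,f^*\cN)\to\Sigma^\infty_{S^1}\Th(Y,\cN)$.

\begin{lemma}\label{lem:purity}
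Let $\cY$ be a smooth stack with a schematic, separated map of finite type to $\cB$, and let $\cZ\subset\cY$ be a closed substack.
\begin{enumerate}
\item[\rm(i)] If $\cZ$ has codimension at least $c$, then $Q\big((\cY\setminus\cZ)^\flat\to\cY^\flat\big)\in\cS^1(c,c)$.
\item[\rm(ii)] Suppose that $\cZ$ is smooth with normal bundle $\cN$, and that $\cY_0$ is smooth and transverse to $\cZ$. Then the cofibre of $R(\cY\setminus\cZ)\to R(\cY)$ is $Q(\cZ_0\to\cZ^\flat,\cN)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First recall the corresponding facts for a smooth scheme $U$ and a closed subscheme $Z$. If $Z$ is smooth, let $D\to U$ be the deformation to the normal bundle. The purity theorem \cite[\S3.2]{MV} says that
\begin{equation}\label{eq:purity}
U/(U\setminus Z)\longrightarrow D/(D\setminus(Z\times\A^1))\longleftarrow\Th(Z,\cN)
\end{equation}
are motivic equivalences. If $Z$ is arbitrary of codimension at least $c$, we stratify it by smooth subschemes, which is possible as $k$ is perfect. This shows that $Q(U\setminus Z\to U)\in\cS^1(c,c)$.

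We claim that both facts hold for $(\cY,\cZ)$ after applying $\flat$ to every stack involved. The stack $\cB$, and hence $\cY$, is an increasing union of open substacks $[W/\GL_m]$ with $W\in\Sm$. As a Zariski sheaf, $[W/\GL_m]$ is the colimit of the simplicial scheme $W\times\GL_m^\bullet$. Deformation to the normal bundle commutes with smooth base change. So we may assume that $\cY$ is a scheme.

By Lemma \ref{lem:fibre}(ii), the map $\cY\to B$ becomes null-homotopic on a Nisnevich cover. Passing to the terms of its \v Cech nerve, we may assume that it is null-homotopic. Then $X^\flat\simeq X\times\Omega B$, naturally for $X$ over $\cY$. Smashing with $(\Omega B)_+$ preserves motivic equivalences and the class $\cS^1(c,c)$. This proves the claim, and with it (i).

In (ii), transversality implies that the strict fibre of the deformation space of $(\cY,\cZ)$ is the deformation space of $(\cY_0,\cZ_0)$. So the natural transformation $X_0\to X^\flat$ maps the zigzag \eqref{eq:purity} for $(\cY_0,\cZ_0)$ to the one for $(\cY^\flat,\cZ^\flat)$. Taking cofibres gives (ii).
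\end{proof}

\begin{lemma}\label{lem:untwist}
Let $f:X\to Y$ be a map of presheaves and $0\to\cO^a\to W\to\cN\to0$ an exact sequence of vector bundles on $Y$, with $\cN$ of rank $c$. Suppose that the map $Y\to\Lm B\GL_{a+c}$ classifying $W$ is null-homotopic. Then the image of $Q(f,\cN)$ in $\SH(k)$ is $\Sigma^{2c,c}Q^{\st}(f)$.
\end{lemma}

\begin{proof}
The splittings of the sequence form a torsor under a vector bundle on $Y$. Pulling back to this torsor changes no motivic homotopy type, so $Q(f,W)\simeq\Sigma^{2a,a}Q(f,\cN)$.

Put $m=a+c$. Then $W\setminus0=Y\times_{B\GL_m}BH_m$. By Lemma \ref{lem:pull}(i), the null-homotopy identifies $\Lm(W\setminus0)$ with $\Lm Y\times\Lm(\A^m\setminus0)$ over $\Lm Y$, and likewise over $X$. Hence $Q(f,W)\simeq\Sigma^{2m,m}Q(f)$. Finally, $\Sigma^{2a,a}$ is invertible in $\SH(k)$.
\end{proof}

\section{Finite-dimensional approximations.}\label{sec:approx}

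For the induction we need a version of Theorems \ref{thm:P} and \ref{thm:G} in families.

\medskip\noindent{\bf Definition.}
Put $\delta=0$ if $r=1$ and $\delta=1$ if $r\geq2$. Let $T\in\Sm$ and let $K$ be a vector bundle of rank $r$ on $C\times T$. We call $K$ \emph{$e$-negative} if
$$\mu_{\max}(K_t)\leq1-2g-\delta-e\quad\text{for every geometric point }t\text{ of }T.$$
Let $\cA(T,K)$ be the stack of triples $(t,V,s)$ with $t\in T$, $V\in\cB$ and $s\in\Hom(K_t,V)$. Let $\cE(T,K)$ be the open substack where $s$ is the inclusion of a subbundle. Its complement plays the role of the discriminant.

\begin{prop}\label{prop:main}
Let $e\geq1$ and let $K$ be $e$-negative. Then $R(\cE(T,K))$ lies in $\cS^1(n-1,n)$, and its image in $\SH(k)$ lies in $\cS((n-1)e,ne)$.
\end{prop}

We may assume that $T$ is connected. Until the end of the proof we fix $T,K,e$, write $\cA=\cA(T,K)$, and put
$$\chi=\chi(K_t^\vee\otimes V),\qquad\nu=\dim T+\dim\cB+\chi .$$

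\subsection{A stratification of the discriminant.}

For $j\geq1$, let $T_j\to T$ be the scheme of inclusions $K_t\subset K'$ of colength $j$ with $K'$ locally free. It is the Quot scheme of length $j$ quotients of $K^\vee$. It is smooth and projective over $T$ of relative dimension $rj$, with relative tangent space $\Ext^1(K'/K_t,K')$. Let $K_j$ be the universal bundle $K'$.

Since $\mu_{\max}(K')\leq\mu_{\max}(K_t)+j$, the bundle $K_j$ is $(e-j)$-negative. In particular $H^1(K'^\vee)=0$ for $j\leq e$. So $\cA_0$ is a vector bundle of rank $\chi$ over $T$, and $\cA(T_j,K_j)_0$ is a vector bundle of rank $\chi-Nj$ over $T_j$ for $j\leq e$.

Let $W_j$ be the vector bundle of rank $Nj$ on $T_j\times\cB$ with fibre $\Ext^1(K'/K_t,V)$. The exact sequence
$$0\to\Hom(K',V)\to\Hom(K_t,V)\to\Ext^1(K'/K_t,V)$$
exhibits $\cA(T_j,K_j)$ as the zero locus of a section $\sigma$ of $W_j$ over $\cA\times_TT_j$. Hence $\cA(T_j,K_j)\to\cA$ is proper. Let $\cA^j\subset\cA$ be the complement of its image.

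A map $s$ which is not injective extends to bundles $K'$ of every colength: allow poles along a line subbundle of its kernel. So $\cA^j$ consists of the injective maps whose cokernel has torsion of length less than $j$. We obtain a filtration by open substacks
$$\cE(T,K)=\cA^1\subset\cA^2\subset\dots\subset\cA^e.$$
Write $\cE_j=\cE(T_j,K_j)$.

\begin{lemma}\label{lem:strata}
{\rm(i)} Each $\cA^j$ is smooth over $T$, of total dimension $\nu$.

{\rm(ii)} For $1\leq j<e$, the map $\cE_j\to\cA^{j+1}$ is a closed immersion with complement $\cA^j$. Its normal bundle $\cN_j$ has rank $nj$ and fits into an exact sequence
$$0\to\mathcal T_{T_j/T}\to W_j\to\cN_j\to0 .$$
The strict fibre $(\cA^{j+1})_0$ is smooth and transverse to $\cE_j$.
\end{lemma}

\begin{proof}
(i) The obstructions to deforming $(V,s)$ over a given deformation of $t$ lie in the cokernel of
$$H^1(\mathcal End_0V)\longrightarrow H^1(K_t^\vee\otimes V),$$
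the map being induced by composition with $s$. If $s$ is injective, the underlying map of sheaves is generically onto, since a linear map defined on a proper subspace extends to an endomorphism of trace zero. On a curve this forces the cokernel on $H^1$ to vanish. The dimension is given by Riemann--Roch.

(ii) The part of $\cA(T_j,K_j)$ lying over $\cA^{j+1}$ is $\cE_j$, and there $K'$ is the saturation of $s$. So $\cE_j\to\cA^{j+1}$ is proper and injective on geometric points, and its image is the complement of $\cA^j$. The derivative of $\sigma$ along the fibres of $T_j\to T$ is, up to sign, the map
$$\Ext^1(K'/K_t,K')\longrightarrow\Ext^1(K'/K_t,V)$$
induced by $K'\subset V$. It is injective because $K'$ is a subbundle. Hence $\cE_j\to\cA^{j+1}$ is unramified, and therefore a closed immersion.

By (i) applied to $K_j$, the stack $\cE_j$ is smooth of dimension $\nu+rj-Nj$. So $\sigma$ vanishes transversally along $\cE_j$, which gives the exact sequence. Finally $(\cE_j)_0$ is open in a vector bundle of rank $\chi-Nj$ over $T_j$. It is thus smooth of codimension $nj$ in the smooth scheme $(\cA^{j+1})_0$, which is the required transversality.
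\end{proof}

\subsection{The last term of the filtration.}

Recall that the Harder--Narasimhan stratum of bundles with graded pieces of ranks $r_i$ and slopes $\mu_1>\mu_2>\cdots$ has codimension
\begin{equation}\label{eq:HN}
\sum_{i<j}r_ir_j(\mu_i-\mu_j+g-1),
\end{equation}
whether or not the determinant is fixed. Every term is non-negative, since for $g=0$ the slopes are integers.

\begin{lemma}\label{lem:HN}
Over an algebraically closed field, let $K'$ be a bundle of rank $r$ on $C$ with $\mu_{\max}(K')\leq1-2g-a$, where $a\geq\delta$ is an integer. Let $V$ lie in a Harder--Narasimhan stratum $\cB_\tau\subset\cB$, and put $h=h^1(K'^\vee\otimes V)$. If $\mu_{\min}(V)\geq-a$, then $h=0$. Otherwise $\codim\cB_\tau-h\geq na$.
\end{lemma}

\begin{proof}
By Serre duality $h=\dim\Hom(V,K'\otimes\omega_C)$, and $\mu_{\max}(K'\otimes\omega_C)\leq-1-a$. Let $V_i$ be a graded piece of $V$ and $x$ a point of $C$. Then $\Hom(V_i,K'\otimes\omega_C(-mx))=0$ as soon as $m>-1-a-\mu_i$, and lowering $m$ by one raises the dimension by at most $rr_i$. Therefore
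$$\dim\Hom(V_i,K'\otimes\omega_C)\leq rr_i\max(0,-a-\mu_i).$$
This gives the first assertion.

For the second, let the pieces of slope less than $-a$ have total rank $b$ and total degree $-\beta$. Then $0<b<N$ and $h\leq r(\beta-ab)$. The terms of \eqref{eq:HN} which pair these pieces with the others add up to $N\beta+b(N-b)(g-1)$. Hence
$$\codim\cB_\tau-h\ \geq\ n\beta+rab+b(N-b)(g-1).$$
If $g\geq1$, this is at least $n\beta\geq na$. If $g=0$, then $\beta\geq b(a+1)$, and the right side is at least $b(na+ra-r+1)$. This is at least $na$, since $a\geq1$ or $r=1$.
\end{proof}

\begin{lemma}\label{lem:last}
$R(\cA^e)\in\cS^1(ne-1,ne)$.
\end{lemma}

\begin{proof}
Let $\cB^+\subset\cB$ be the open substack where $\mu_{\min}(V)\geq-e-\delta$, and let $\cA^+\subset\cA$ be its preimage. Apply Lemma \ref{lem:HN} to the bundles $K_t$, with $a=e+\delta$. It shows that $\cA^+$ is a vector bundle of rank $\chi$ over $T\times\cB^+$. It also shows that
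$$\codim(\cB\setminus\cB^+)\geq ne,\qquad\dim(\cA\setminus\cA^+)\leq\nu-ne,$$
because the fibre of $\cA$ over $(t,V)$ has dimension $\chi+h$.

Next apply the lemma to the fibres of $K_e$, with $a=\delta$. It gives $h\leq\codim\cB_\tau$ on every stratum. Thus $\cA(T_e,K_e)$, and with it its image $\cA\setminus\cA^e$, has dimension at most $\nu+re-Ne=\nu-ne$.

Consequently the three open immersions of smooth stacks in
$$\cA^e\ \supset\ \cA^e\cap\cA^+\ \subset\ \cA^+\longrightarrow T\times\cB^+\ \subset\ T\times\cB$$
have complements of codimension at least $ne$, and the remaining arrow is a motivic equivalence. Since $\Lm(T\times\cB^\flat)\simeq\Lm T$, Lemma \ref{lem:purity}(i) gives
$$Q\big((\cA^e)^\flat\to T\big)\in\cS^1(ne,ne).$$

On the other hand, $(\cA^e)_0$ is the complement of the image of $\cA(T_e,K_e)_0$ in the vector bundle $\cA_0\to T$. That image has codimension at least $Ne-re=ne$. So $Q((\cA^e)_0\to T)\in\cS^1(ne,ne)$ as well. The spectrum $R(\cA^e)$ is the fibre of the map from the second of these cofibres to the first.
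\end{proof}

\subsection{Proof of Proposition \ref{prop:main}.}

Let $f_j:(\cE_j)_0\to\cE_j^\flat$ be the natural map. By Lemmas \ref{lem:purity}(ii) and \ref{lem:strata} there are cofibre sequences
$$R(\cA^j)\longrightarrow R(\cA^{j+1})\longrightarrow Q(f_j,\cN_j)\qquad(1\leq j<e).$$
So $R(\cE(T,K))=R(\cA^1)$ is an iterated extension of
\begin{equation}\label{eq:pieces}
R(\cA^e)\qquad\text{and}\qquad\Sigma^{-1}Q(f_j,\cN_j),\quad1\leq j<e.
\end{equation}
The first of these lies in $\cS^1(ne-1,ne)$ by Lemma \ref{lem:last}. The others lie in $\cS^1(nj-1,nj)$, because $\cN_j$ has rank $nj$. This proves the first assertion.

We prove the second by induction on $e$, for all $(T,K)$ at once. As $ne-1\geq(n-1)e$, the first object in \eqref{eq:pieces} lies in the required class. This settles the case $e=1$.

Now let $1\leq j<e$. Choose a finite open cover of $T_j$ on whose members both $\mathcal T_{T_j/T}$ and the restriction of $W_j$ to $T_j\times\pt$ are trivial. By Zariski descent, $Q(f_j,\cN_j)$ is a colimit of the spectra $Q(f_U,\cN_j)$, where $U$ runs through the intersections of members of the cover and $f_U$ is the map $\cE(U,K_j)_0\to\cE(U,K_j)^\flat$.

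On $\cE(U,K_j)^\flat$, the bundle $W_j$ is pulled back from $U\times\cB^\flat$. The inclusion $U\times\pt\to U\times\cB^\flat$ is a motivic equivalence, so the classifying map of $W_j$ to $\Lm B\GL_{Nj}$ is null-homotopic. By Lemma \ref{lem:untwist} and the exact sequence of Lemma \ref{lem:strata}, the image of $Q(f_U,\cN_j)$ in $\SH(k)$ is $\Sigma^{2nj,nj}Q^{\st}(f_U)$.

Since $K_j$ is $(e-j)$-negative, the inductive hypothesis gives
$$Q^{\st}(f_U)\in\cS\big((n-1)(e-j),\,n(e-j)\big).$$
Hence the image of $\Sigma^{-1}Q(f_j,\cN_j)$ lies in $\cS((n-1)e+j-1,\,ne)$, which is contained in $\cS((n-1)e,ne)$. \qed

\subsection{Proof of Theorems \ref{thm:P} and \ref{thm:G}.}

Let $\mathcal K$ be the stack of bundles of rank $r$ and degree $-d$ on $C$, and $\mathcal K^e\subset\mathcal K$ the open substack of $e$-negative ones. Let $\cE\supset\cE^e$ be their preimages in $\Bun_P$. For $T\in\Sm$, a map $T\to\mathcal K^e$ is an $e$-negative bundle $K$, and the pullback of $\cE^e$ along it is $\cE(T,K)$. Every presheaf is a colimit of representable ones, so $R(\cE^e)$ is a colimit of spectra $R(\cE(T,K))$. By Proposition \ref{prop:main},
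\begin{equation}\label{eq:global}
(\cE^e)_0\longrightarrow(\cE^e)^\flat\quad\text{is an $((n-1)e,ne)$-equivalence.}
\end{equation}
By Lemma \ref{lem:fibre}(i), $\cE_0\to\Lm(\cE^\flat)$ is the map $i_d$. For $r=1$ and $e=d-2g+1$ we have $\mathcal K^e=\mathcal K$, so \eqref{eq:global} is Theorem \ref{thm:P}.

Let $r\geq2$, so that $(\cE^e)_0=\Mor_d^e$. A bundle in $\mathcal K\setminus\mathcal K^e$ has a first Harder--Narasimhan piece of slope $\mu>-2g-e$. Its rank $b$ is less than $r$, since $-d/r\leq-2g-e$. By \eqref{eq:HN}, the corresponding stratum has codimension at least
$$b(d+r\mu)+b(r-b)(g-1)\ \geq\ b\big(d-r(2g+e)-r\big)\ \geq\ ne .$$
The map $\cE\to\mathcal K$ is smooth, by the proof of Lemma \ref{lem:strata}(i). So $(\cE^e)^\flat\to\cE^\flat$ is an $(ne,ne)$-equivalence by Lemma \ref{lem:purity}(i). Together with \eqref{eq:global}, this proves the first part of Theorem \ref{thm:G}.

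If $g=0$, every subbundle $K\subset\cO^N$ has $H^1(K^\vee)=0$, so $\Mor_d(\PP^1,\Gr)\to\mathcal K$ is smooth. Hence $\Mor_d^e$ has a complement of codimension at least $ne$ in the smooth scheme $\Mor_d(\PP^1,\Gr)$. Its inclusion is therefore an $(ne,ne)$-equivalence, and the second part follows. \qed

\section{Proof of Theorem \ref{thm:U} and Corollary \ref{cor:F}.}\label{sec:unstable}

From now on $r=1$, $n\geq3$ and $k$ is infinite. The classes $\cS^1(0,3)$ and $\cS(0,3)$ are the non-negative parts of $t$-structures on the localizing subcategories which they generate. Stabilization with respect to $\Gm$ carries the first class into the second. We need the following case of a conjecture of Bachmann and Yakerson \cite{BY}.

\begin{thm}[T. Bachmann, \cite{B2}]\label{thm:B}
Over a perfect field, $\Gm$-stabilization followed by truncation is an equivalence between the hearts of these two $t$-structures.
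\end{thm}

\paragraph{Proof of Theorem \ref{thm:U}(i).}
Put $e=d-2g+1$ and $\cE=\cE(\operatorname{Spec}k,M^{-1})$. This is the fibre of $\Bun_P\to\Pic$ over $M$, and $\Pic$ is a motivic space. By Lemmas \ref{lem:pull}(i) and \ref{lem:fibre}(i), the map $\cE_0\to\Lm(\cE^\flat)$ is our map $f:A(M)\to F(M)$. Proposition \ref{prop:main} gives
$$Q(f)\in\cS^1(n-1,3),\qquad Q^{\st}(f)\in\cS((n-1)e,3).$$
Suppose that $Q(f)\in\cS^1(a,3)$ with $a<(n-1)e$. Under the equivalence of Theorem \ref{thm:B}, the $a$-th homotopy object of $Q(f)$ corresponds to that of $Q^{\st}(f)$, which is zero. So $Q(f)\in\cS^1(a+1,3)$. By induction $Q(f)\in\cS^1((n-1)e,3)$, and in particular $Q(f)$ is $(n-1)e$-connective.

Both spaces are simply connected. The variety $A(M)$ is the complement of a closed set of codimension at least $n\geq3$ in an affine space. Over an infinite field such a complement is $\A^1$-simply connected \cite[Theorem 4.1]{AD}. For a finitely generated field $k'/k$, the space $F(M)(k')$ consists of the sections over $C_{k'}$ of a locally trivial bundle with fibre $\Lm(\A^{n+1}\setminus0)$. This fibre is $(n-1)$-connected \cite{M2}, so the space of sections is $(n-2)$-connected. By the criterion used in Lemma \ref{lem:fibre}, so is $F(M)$.

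We conclude by the relative Hurewicz theorem (\cite[Chapter 6]{M2}, \cite{AWW}): a map of simply connected motivic spaces with $p$-connective $S^1$-stable cofibre is $(p-1)$-connected. \qed

\paragraph{Proof of Theorem \ref{thm:U}(ii).}
Let $M=\cO(d)$. The source and target of $i_d$ lie over the degree $d$ component of $\Pic$, which is the connected motivic space $B\Gm$. By Lemma \ref{lem:pull}(i), the induced map of fibres is $\Lm A(M)\to F(M)$. So $i_d$ is $q$-connected.

Now trivialize $M$ at $\infty$ and evaluate there. This gives compatible maps from $\Lm A(M)$ and $F(M)$ to $\Lm(\A^{n+1}\setminus0)$. The fibre of the second is the degree $d$ part of $\Omega^{2,1}\PP^n$. Since $\PP^1\simeq S^1\wedge\Gm$, the space $\Omega^{2,1}\PP^n$ is a group object. Translation by a $k$-point of $\Rat_d^n$ identifies its degree $d$ part with the degree zero part, which is $\Omega^{2,1}(\A^{n+1}\setminus0)$.

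To find the fibre of the first map, let $H=H_{n+1}$. The evaluation $A(M)\to\A^{n+1}\setminus0=\GL_{n+1}/H$ is $\GL_{n+1}$-equivariant with strict fibre $\Rat_d^n$. Hence
$$A(M)=[\Rat_d^n/H]\times_{BH}(\A^{n+1}\setminus0),\qquad\Rat_d^n=[\Rat_d^n/H]\times_{BH}\pt .$$
By Lemma \ref{lem:pull}(i), the fibre of $\Lm A(M)\to\Lm(\A^{n+1}\setminus0)$ is $\Lm\Rat_d^n$. So $\Lm\Rat_d^n\to\Omega^{2,1}(\A^{n+1}\setminus0)$ is a base change of $\Lm A(M)\to F(M)$, and it is $q$-connected by (i). This also proves Theorem \ref{thm:intro}. \qed

\paragraph{Proof of Corollary \ref{cor:F}.}
For $d=1$, Theorem \ref{thm:U}(ii) gives a pointed $(2n-3)$-connected map
$$\varphi:\A^n\setminus0\simeq\Rat_1^n\longrightarrow\Omega^{2,1}(\A^{n+1}\setminus0).$$
Its adjoint $u$ is a self-map of the motivic sphere $\Sigma^{2,1}(\A^n\setminus0)\simeq\A^{n+1}\setminus0$, and $\varphi=\Omega^{2,1}u\circ E$.

By Morel's computations \cite[Chapter 6]{M2}, the homotopy classes of such self-maps form the Grothendieck--Witt ring $GW(k)$. Moreover $E$ is an isomorphism on $\pi_{n-1}=\mathbf K_n^{MW}$, and $\Omega^{2,1}u$ acts on this sheaf as multiplication by the class of $u$ in $GW(k)=\operatorname{End}(\mathbf K^{MW}_n)$. Since $n-1<2n-3$, the map $\varphi$ is an isomorphism on $\pi_{n-1}$. Hence the class of $u$ is a unit, and $u$ is an equivalence. Thus $E$ is $(2n-3)$-connected. \qed

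\begin{thebibliography}{AHW2}

\bibitem[AKY]{AKY} M. Adamaszek, A. Kozlowski and K. Yamaguchi, Spaces of algebraic and continuous maps between real algebraic varieties, Q. J. Math. 62 (2011); arXiv:0809.4893.

\bibitem[ABH]{ABH} A. Asok, T. Bachmann and M. J. Hopkins, On $\PP^1$-stabilization in unstable motivic homotopy theory, arXiv:2306.04631.

\bibitem[AD]{AD} A. Asok and B. Doran, $\A^1$-homotopy groups, excision, and solvable quotients, Adv. Math. 221 (2009).

\bibitem[AHW1]{AHW1} A. Asok, M. Hoyois and M. Wendt, Affine representability results in $\A^1$-homotopy theory I: vector bundles, Duke Math. J. 166 (2017).

\bibitem[AHW2]{AHW2} A. Asok, M. Hoyois and M. Wendt, Affine representability results in $\A^1$-homotopy theory II: principal bundles and homogeneous spaces, Geom. Topol. 22 (2018).

\bibitem[AWW]{AWW} A. Asok, K. Wickelgren and B. Williams, The simplicial suspension sequence in $\A^1$-homotopy, Geom. Topol. 21 (2017).

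\bibitem[AB]{AB} M. F. Atiyah and R. Bott, The Yang--Mills equations over Riemann surfaces, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem[B1]{B1} T. Bachmann, Affine Grassmannians in $\A^1$-homotopy theory, Selecta Math. 25 (2019).

\bibitem[B2]{B2} T. Bachmann, The zeroth $\PP^1$-stable homotopy sheaf of a motivic space, J. Inst. Math. Jussieu 22 (2023).

\bibitem[BY]{BY} T. Bachmann and M. Yakerson, Towards conservativity of $\Gm$-stabilization, Geom. Topol. 24 (2020).

\bibitem[Ca]{Ca} C. Cazanave, Algebraic homotopy classes of rational functions, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[FW]{FW} B. Farb and J. Wolfson, Topology and arithmetic of resultants, I, New York J. Math. 22 (2016).

\bibitem[GW]{GW} C. G\'omez-Gonz\'ales and J. Wolfson, Problems in arithmetic topology, arXiv:2012.15434.

\bibitem[HK]{HK} A. Hogadi and G. Kulkarni, Gabber's presentation lemma for finite fields, J. Reine Angew. Math. 759 (2020).

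\bibitem[Hor]{Hor} G. Horel, Motivic homological stability for configuration spaces of the line, Bull. Lond. Math. Soc. 48 (2016).

\bibitem[Hoy]{Hoy} M. Hoyois, The six operations in equivariant motivic homotopy theory, Adv. Math. 305 (2017).

\bibitem[Ki]{Ki} F. Kirwan, On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles, Ark. Mat. 24 (1986).

\bibitem[La]{La} G. Laumon, Faisceaux automorphes li\'es aux s\'eries d'Eisenstein, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[Li]{Li} H. Lindel, On the Bass--Quillen conjecture concerning projective modules over polynomial rings, Invent. Math. 65 (1981).

\bibitem[M1]{M1} F. Morel, The stable $\A^1$-connectivity theorems, $K$-Theory 35 (2005).

\bibitem[M2]{M2} F. Morel, $\A^1$-algebraic topology over a field, Lecture Notes in Math. 2052, Springer, 2012.

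\bibitem[MV]{MV} F. Morel and V. Voevodsky, $\A^1$-homotopy theory of schemes, Publ. Math. IH\'ES 90 (1999).

\bibitem[Mo]{Mo} J. Mostovoy, Spaces of rational maps and the Stone--Weierstrass theorem, Topology 45 (2006); Truncated simplicial resolutions and spaces of rational maps, Q. J. Math. 63 (2012).

\bibitem[Se]{Se} G. Segal, The topology of spaces of rational functions, Acta Math. 143 (1979).

\end{thebibliography}
\end{document}
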